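\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\title{\it Unlikely relations between polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

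\begin{document}
\maketitle

\noindent{\it Abstract}.\,- We study the $\Q$-linear relations, modulo products, between motivic multiple polylogarithms at algebraic points. In each weight $m\geq 2$, we show that the relations with a given number of terms fall into finitely many algebraic families. Nothing is assumed on their coefficients, nor on the degrees or heights of the arguments. This follows from a specialization theorem: in a family of mixed Tate motives over a base of any dimension, the motivic Lie algebra is constant in degrees $\geq 2$ on the algebraic points of a dense Zariski open set. We deduce the motivic form of the Zilber--Pink conjecture for such families over a curve.

\tableofcontents

\section{Introduction}

\subsection{Results and plan of the proof}

Let $\cL=\bigoplus_{m\geq1}\cL_m$ be the Lie coalgebra of mixed Tate motives over $\Qb$. To each $\mathbf a=(a_0,\dots,a_{m+1})\in\Qb^{\,m+2}$, Goncharov \cite{G2} attaches an element $I(\mathbf a)\in\cL_m$. It is the motivic version, modulo $2\pi i$ and modulo products, of the regularized iterated integral
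$$\int_{a_0}^{a_{m+1}}\frac{dt}{t-a_1}\circ\cdots\circ\frac{dt}{t-a_m}.$$
Up to sign, the multiple polylogarithms of weight $m$ are of this form; for instance ${\rm Li}_m(x)=-I(0,1,0,\dots,0,x)$. We have $\cL_1=\Qb^*\otimes\Q$, while $\cL_2$ is the space spanned by the symbols $[x]$, $x\in\Qb$, modulo the five-term relation.

In weight 1, the identities $\log x^n=n\log x$ give infinitely many families of relations with two terms. Their analogues in higher weight, the distribution relations, have $n+1$ terms. We prove that this growth of the length cannot be avoided.

\begin{theorem}
Let $m\geq2$, let $X/\Qb$ be a variety, and let $\mathbf a_1,\dots,\mathbf a_r:X\to\mathbb A^{m+2}$ be morphisms. For $x\in X(\Qb)$, put
$$R(x)=\{(n_1,\dots,n_r)\in\Q^r:\ n_1I(\mathbf a_1(x))+\dots+n_rI(\mathbf a_r(x))=0\ \text{ in }\cL_m\}.$$
Then $X$ is a finite union of locally closed subvarieties, on each of which $R(x)$ is constant.
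\end{theorem}

\begin{corollary}
Fix $m\geq 2$ and $r\geq1$.

{\rm (i)} There is a constant $c(m,r)$ such that any $r$ linearly dependent elements $I(\mathbf a_i)\in\cL_m$ satisfy a non trivial relation with integer coefficients of absolute value at most $c(m,r)$.

{\rm (ii)} Let $\Gamma\subset\cL_m$ be a subspace of finite dimension, such as $K_{2m-1}(F)\otimes\Q$ for a number field $F$. The elements of $\Gamma$ which are $\Q$-linear combinations of at most $r$ elements $I(\mathbf a)$ form a finite union of subspaces of dimension $\leq r$.
\end{corollary}

Theorem 1 is a consequence of a statement on Galois groups. Consider a family $(E_x)$ of mixed Tate motives over a smooth irreducible variety $X$, in the sense of \S1.2. All the $E_x$ have the same underlying graded space $E$. Let $\fu_x=\bigoplus_{m\geq1}\fu_{x,m}\subset\End(E_\C)$ be the complexified Lie algebra of the unipotent radical of the motivic Galois group of $E_x$, and let $\fu$ be the Lie algebra generated by all the $\fu_x$.

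\begin{theorem}
There is a dense Zariski open subset $X^\circ\subset X$ such that $\fu_{x,m}=\fu_m$ for all $x\in X^\circ(\Qb)$ and all $m\geq2$.
\end{theorem}

On $X^\circ$, the only accidents are thus multiplicative relations. In the Appendix, we combine this with a theorem of Maurin and obtain:

\begin{theorem}
If $X$ is a curve, then $\fu_x$ has codimension $\geq2$ in $\fu$ for only finitely many $x\in X(\Qb)$.
\end{theorem}

To prove Theorem 2, we consider a generic sequence of exceptional points, and sort the rational functions on $X$ according to the growth of their heights along it. This yields one bounded scale and finitely many unbounded ones. A relation of weight 2 provides an alternating form, for which both the tangent spaces to $X$ and the valuations of the point are isotropic. The geometry of these forms is studied in \S2, and each single scale is treated in \S3.

The main difficulty is that a relation with large coefficients can link different scales. In \S4, tame symbols turn such a link into a large common divisor of numbers of the form $\alpha-1$, which an interpolation determinant rules out. In \S5, we degenerate $\fu$ to a product indexed by the scales, and pass from weight 2 to all weights.

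\subsection{Families of mixed Tate motives}

We use the following facts from \cite{DG}, \S\S1--2. Over a number field $F$, mixed Tate motives form a Tannakian category, with a fibre functor to graded $\Q$-vector spaces whose group is $\G_m\ltimes U_F$. The Lie algebra of the pro-unipotent group $U_F$ is graded in degrees $m\geq1$, and $\cL(F)$ is its graded dual. These duals inject into each other under field extensions, and $\cL$ is their union. The elements of $\cL_m(F)$ which vanish on commutators form the space $K_{2m-1}(F)\otimes\Q$.

Let $\sigma:F\to\C$ be an embedding, let $P$ be the period matrix of a motive at $\sigma$, and let $\epsilon$ act by $(-1)^n$ in degree $n$. The {\it single-valued period matrix} $S_\sigma=P\bar P^{-1}\epsilon$ (cf.\ \cite{Br}) defines a point of $U_F(\C)$. On $F^*$, its logarithm is $\log|\sigma(\cdot)|^2$. On $K_{2m-1}(F)$, it is a non zero multiple of the regulator at $\sigma$. By Borel's theorem (see \cite{Bu}), the regulators at all $\sigma$ separate the points of $K_{2m-1}(F)\otimes\C$ when $m\geq2$. By Dirichlet's theorem, the maps $\log|\cdot|_v$ at all places do the same for $F^*\otimes\C$.

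\medskip
Let now $X$ be a smooth geometrically irreducible variety over a number field $k\subset\Qb$, and put $K=\Qb(X)$. We write $X(\C)$ for the complex points of the $\Q$-scheme $X$. It has one connected component for each embedding of $k$. A {\it family of mixed Tate motives} over $X$ consists of a graded $\Q$-vector space $E$ of finite dimension, a motive $E_x$ over $k(x)$ with underlying space $E$ for each closed point $x$, and a matrix $\Theta\in\mathcal O(X)^*\otimes\End(E)_1$, subject to three conditions.

\smallskip
(F1) The matrix coefficients of degree 1 of $E_x$ are given by $\Theta(x)$.

(F2) With $\Omega=d\log\Theta$, the system $dP=\Omega P$ is integrable, and its local system of solutions on $X(\C)$ has a $\Q$-structure whose fibres at algebraic points are the Betti realizations of the $E_x$.

(F3) The entries of $\Theta\wedge\Theta$ are linear combinations of elements $f\wedge(1-f)$ of $\Lambda^2(K^*\otimes\Q)$.

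\smallskip
Direct sums of families are families. Constant motives are families, since $K_2(\Qb)=0$.

Iterated integrals give the main example. Let $a_0,\dots,a_{m+1}\in\mathcal O(X)$ have differences which are zero or invertible. Take for $E_x$ the motivic torsor of paths from $a_0(x)$ to $a_{m+1}(x)$ on the line punctured at the $a_i(x)$, truncated in length $m$. A basis of $E$ is given by the words of length $\leq m$ in the $a_i$, and $I(\mathbf a(x))$ is a matrix coefficient. Write $(ab)$ for the class of $a-b$ in $K^*\otimes\Q$, with $(aa)=0$. Frame each word by $a_0$ and $a_{m+1}$. The deletion of a letter $b$ with neighbours $a,c$ then contributes $(bc)-(ab)$ to the corresponding entry of $\Theta$. Condition (F1) is Goncharov's description of the Galois action (\cite{G2}, Theorem 1.2 and \S3), and (F2) is the differential equation of iterated integrals (\cite{G1}, \S\S2 and 5). In $\Theta\wedge\Theta$, the deletions of two non adjacent letters cancel. Those of two adjacent letters $b,c$, lying between $a$ and $d$, contribute $\pm(\langle abc\rangle+\langle bdc\rangle)$, where
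$$\langle abc\rangle=(ab)\wedge(bc)+(bc)\wedge(ca)+(ca)\wedge(ab).$$
This element is zero if two letters coincide, and is $\pm f\wedge(1-f)$ with $f=(a-b)/(a-c)$ otherwise. So (F3) holds.

\medskip
For any family, (F2) shows that $S=P\bar P^{-1}\epsilon$ is a single-valued real analytic function on $X(\C)$, with
\begin{equation}\label{ode}
dS=\Omega S+S\bar\Omega .
\end{equation}
We write $s=\log S=s_1+s_2+\cdots$ for its logarithm and its homogeneous components. Let $M\subset K^*\otimes\Q$ be the span of the entries of $\Theta$. Through $\Theta$, the space $N={\rm Hom}(M,\R)$ embeds in $\End(E_\R)_1$. A point $x\in X(\Qb)$ and a place $v$ define a vector $\rho_v(x)\in N$, namely $f\mapsto\log|f(x)|_v$.

\begin{lemma}\label{gen}
The Lie algebra $\fu_x$ is generated by the $\rho_v(x)$ and by the $s_m(y)$, where $y\in X(\C)$ runs over the conjugates of $x$. The Lie algebra $\fu$ is generated by $N$ and by all the $s_m(y)$, $y\in X(\C)$.
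\end{lemma}

\begin{proof}
The elements listed lie in $\fu_x$. A homogeneous linear form on $\fu_x/[\fu_x,\fu_x]$ which kills them is an element of some $K_{2m-1}(k(x))\otimes\C$, and is zero by the theorems of Dirichlet and Borel. As $\fu_x$ is nilpotent, they generate it. The second assertion follows, because the $\rho_v(x)$ span $N$ when $x$ varies, and the algebraic points are dense in $X(\C)$.
\end{proof}

In particular, $\fu$ does not change when we enlarge $k$ or shrink $X$, which we shall do freely.

\subsection{The context}

(i) In weight 1, the points where independent non constant functions take multiplicatively dependent values are Zariski dense. What can be proved there is bounded height (\cite{BMZ}, \cite{Ha}), or finiteness under more relations (\cite{Mau}). Part (i) of the Corollary is closer in shape to Mann's theorem \cite{Man} on vanishing sums of roots of unity.

\smallskip
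(ii) Klingler \cite{Kl} asks for a description of the locus where the motivic Galois group of a family drops, and formulates a Zilber--Pink conjecture for its Hodge-theoretic counterpart. In our situation, the differential equation propagates the relations of degree $\geq2$ along the loci defined by those of degree 1. They therefore increase the codimension in the period domain, but not in $X$. With dimensions counted as in \cite{BKU}, the Zilber--Pink principle predicts that they are not Zariski dense. Theorem 2 proves this prediction for motivic Galois groups. To replace these by Mumford--Tate groups, one would need the injectivity of the regulator at a single embedding, which is an open transcendence problem. Likewise, Theorem 1 describes all relations between the {\it numbers} only under the period conjecture (cf.\ \cite{G2}, \S1).

\smallskip
(iii) The Zilber--Pink conjecture for abelian varieties over $\Qb$ is proved in the recent preprint \cite{OA}, and an announcement by Alp\"oge for mixed Shimura varieties is reported in \cite{SA}. These statements do not cover Theorem 2: the space $\fu_m$ has Hodge type $(-m,-m)$, which does not occur in a mixed Shimura datum when $m\geq2$.

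\smallskip
(iv) Many identities in weight 2 are collected in \cite{Ki} and \cite{Za}. The closest earlier finiteness results known to us concern the Dehn fillings of a given hyperbolic 3-manifold, whose pseudo complex volumes and Bloch invariants are compared by Agol--Jeon \cite{AJ} and Jeon--Oh \cite{JO}. We know of no published proof of Theorem 1, even for $m=2$.

\smallskip
(v) Several of our arguments adapt known ones. The decomposition of a sequence into height scales, followed by a limit in a Grassmannian, is used in \cite{OA}. There, the scales are compared by Vojta's method, which we do not need. Proposition 1 combines Habegger's use of Ax's theorem and of bigness \cite{Ha} with the comparison of measures of Ullmo \cite{U} and Zhang \cite{Zh}. Proposition 2 uses Laurent's interpolation determinants, in the manner of \cite{BL}. The first assertion of Lemma \ref{normal} is a form of Andr\'e's normality theorem \cite{An}.

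\medskip
\noindent{\it Theorem 2 $\Rightarrow$ Theorem 1 and its Corollary.} By noetherian induction, it suffices to show that $R(x)$ is constant on a dense open subset of an irreducible $X$. After shrinking $X$, we can form the direct sum $E$ of the families attached to the $\mathbf a_i$. Then $I(\mathbf a_i(x))$ is the pull-back to $\Lie U_{k(x)}$ of a fixed linear form $\xi_i$ on $\End(E)_m$. So $n\in R(x)$ if and only if $\sum n_i\xi_i$ vanishes on $\fu_{x,m}$, and Theorem 2 applies.

Taking $X=(\mathbb A^{m+2})^r$, we see that only finitely many spaces of relations occur, whence (i). For (ii), add to $E$ a constant motive having a basis of $\Gamma$ among its matrix coefficients. There are again finitely many spaces of relations between this basis and the $I(\mathbf a_i)$, and each of them determines the intersection of $\Gamma$ with the span of the $I(\mathbf a_i)$. \qed

\section{Steinberg forms}

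\subsection{Notation and tame symbols}

In \S\S2--4, $M$ is any finite dimensional subspace of $K^*\otimes\Q$, and $N={\rm Hom}(M,\R)$. We write $[f]$ for the class of $f\in K^*$. The {\it rational hull} of a subset of $N_\C$ is the smallest subspace defined over $\Q$ which contains it.

A basis of $M$ chosen in $K^*$ maps $X$ to a torus with Lie algebra $N_\C$. We denote by $W$ the closure of the image, and by $\rho+i\theta$ the logarithm of this map. Let $\cT_y\subset N_\C$ be the image of $\Omega=d\rho+id\theta$ at $y\in X(\C)$. An assertion holds {\it generically} if it holds on a dense Zariski open subset of the component of $X(\C)$ under consideration. Generically, $\cT_y$ is the tangent space to $W$. When $y$ runs over a Zariski dense subset of a component, the $\cT_y$ span $N^{geo}_\C$, where $N^{geo}$ is the annihilator of the constants in $M$. Indeed, a linear relation between logarithmic differentials gives the same relation between divisors.

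\medskip
A {\it Steinberg form} is an alternating form $\omega\in\Lambda^2M_\R$ on $N$ which can be written
$$\omega=\sum c_f\,[f]\wedge[1-f]\qquad(c_f\in\R,\ f\in K\setminus\{0,1\}),$$
that is, which vanishes in $K_2(K)\otimes\R$. Field extensions induce injections on $K_2\otimes\R$, by the norm for finite ones and by specialization for purely transcendental ones. So the $f$ can be chosen in any subfield over which $\omega$ is defined, such as $\Qb(W)$. We call $\omega$ {\it reduced} if its kernel contains no non zero rational vector. This can always be achieved by decreasing $M$.

A Steinberg form vanishes on each $\cT_y$. Let $D$ be the Bloch--Wigner dilogarithm \cite{Za}. The function $D_\omega=\sum c_fD(f)$ is bounded and satisfies
\begin{equation}\label{bw}
dD_\omega=\omega(\rho,d\theta),
\end{equation}
so $\omega$ determines it up to a locally constant function.

Given an absolute value, put $\lambda(z)=-\log|1-z|$ and $\lambda^+=\max(\lambda,0)$. Comparing the coefficients of $[f]$ and of $[1-f]$, we find
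\begin{equation}\label{tame}
\log|z|\,[1-f]-\log|1-z|\,[f]=\lambda^+(z)[f]-\lambda^+(1-z)[1-f]+\lambda^+\!\big(1-\tfrac1z\big)\big[1-\tfrac1f\big]+e\,[f],
\end{equation}
where $e=0$ in the ultrametric case, and $|e|\leq\log2$ otherwise.

\begin{lemma}\label{temp}
Let $K'\supset\Qb$ be algebraically closed in $K$, and let $N'$ be the annihilator of $M\cap(K'^*\otimes\Q)$. If a Steinberg form $\omega$ vanishes on $N'$, then $N'\subset\ker\omega$.
\end{lemma}

\begin{proof}
The discrete valuations $\nu$ of $K$ which are trivial on $K'$ span $N'$. For such a $\nu$, the element $\omega(\nu,\cdot)\in M_\R$ kills $N'$, so it lies in $K'^*\otimes\R$. By (\ref{tame}), it is also a real combination of functions congruent to 1 at $\nu$. Since $K'$ embeds in the residue field of $\nu$, it is zero.
\end{proof}

\subsection{Two applications of Ax's theorem}

Let $\Lambda$ be a small connected complex submanifold of a torus, with a logarithm $\ell$ and Zariski closure $Z$. Let $U$ be the span of its tangent spaces in the Lie algebra, and let $U'$ be the rational hull of $U$. By Ax's theorem (\cite{Ax}, Theorem 3), the Zariski closure of the graph of $\ell$ has dimension at least $\dim U'+\dim\Lambda$. This closure lies in $Z\times(\ell(w)+U)$ for $w\in\Lambda$, and $T_wZ+U\subset U'$. Counting dimensions, we obtain:

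\medskip
\noindent(Ax) {\it If $T_wZ\cap U=T_w\Lambda$ at a point $w\in\Lambda$ which is smooth on $Z$, then $T_wZ+U=U'$, and the graph of $\ell$ is Zariski dense in $Z\times(\ell(w)+U)$.}

\begin{lemma}\label{trans}
Let $V\subset N$ be a real subspace such that $\cT_y\cap V_\C\neq0$ generically. Then there is a rational subspace $U'\neq0$ such that

{\rm (i)} $U'\subset\cT_y+V_\C$ generically;

{\rm (ii)} $U'\subset\ker\omega$ for every Steinberg form $\omega$ which vanishes on $V$.
\end{lemma}

\begin{proof}
We may take $X=W$, and work on the smooth open set where $\dim(\cT_y\cap V_\C)$ is minimal. For each rational subspace $U'$, the condition $U'\subset\cT_y+V_\C$ is Zariski closed there. Choose a point $y_0$ which is generic over $\Qb$, and which lies outside all those of these countably many closed sets that are proper. Let $\Lambda$ be the local fibre through $y_0$ of the map $\log:W\to N_\C/V_\C$, and define $Z,U,U'$ as above.

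We have $T_w\Lambda=\cT_w\cap V_\C$, $T_wZ\subset\cT_w$ and $U\subset V_\C$. So (Ax) gives $U'=T_wZ+U$ on a dense subset of $\Lambda$. Hence $U'\subset\cT_{y_0}+V_\C$, and (i) follows from the choice of $y_0$.

Let $\omega$ be as in (ii). Both $T_wZ$ and $U$ are isotropic and contain $T_w\Lambda$, so $T_w\Lambda$ is orthogonal to $U'$. Letting $w$ vary, we see that $U$ is orthogonal to $U'$. Therefore $U'=T_wZ+U$ is isotropic. Let $K'$ be the algebraic closure in $K$ of the field generated over $\Qb$ by the characters which kill $U'$. As $y_0$ is generic, the elements of $K'$ are constant on $\Lambda$. Thus $U'$ is the annihilator of $M\cap(K'^*\otimes\Q)$, and Lemma \ref{temp} applies.
\end{proof}

We say that a real analytic submanifold $\Sigma$ of a complex manifold is {\it full} if, at each of its points, $T\Sigma+iT\Sigma$ is the whole tangent space.

\begin{lemma}\label{real}
Let $\omega$ be a reduced Steinberg form and $V\subset N$ an isotropic subspace. The set $W'$ of smooth points of $W(\C)$ where $\cT_y\cap V_\C=0$ is Zariski open and dense. If $\Sigma\subset W'$ is a full submanifold on which $\rho$ takes its values in $V$ and $D_\omega$ is constant, then $\omega(\rho(y),N^{geo})=0$ for all $y\in\Sigma$.
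\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{trans}(ii). On $\Sigma$, we have $\omega(\rho,d\rho)=0$ since $V$ is isotropic, and $\omega(\rho,d\theta)=0$ by (\ref{bw}). As $\Sigma$ is full, $\omega(\rho(y),\cT_y)=0$ for $y\in\Sigma$.

The question is local on $\Sigma$. Embed $\Sigma$ in $W\times\overline W$ by $y\mapsto(y,\bar y)$, and let $\Lambda$ be its complexification. Its dimension is at least $d=\dim W$. Choose the logarithm $\ell=(\ell_1,\ell_2)$ so that $\ell_1+\ell_2=2\rho$ on $\Sigma$. By analytic continuation, the points $(w_1,w_2)$ of $\Lambda$ satisfy
$$\ell_1+\ell_2\in V_\C,\qquad\omega(\ell_1+\ell_2,\cT_{w_1})=0 .$$
By the first relation, every $(t_1,t_2)\in U$ has $t_1+t_2\in V_\C$. Since $\cT_{w_1}\cap V_\C=0$, the space $TZ\cap U$ projects injectively to $T\overline W$. It thus has dimension $\leq d$, and equals $T\Lambda$.

The second relation is algebraic in $(w,\ell)$. By (Ax), it remains true when $w$ and $\ell$ vary independently. Hence $\omega(\rho(y),\cT_{y'})=0$ for all $y,y'\in\Sigma$. Finally $\Sigma$ is Zariski dense in its component, so the $\cT_{y'}$ span $N^{geo}_\C$.
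\end{proof}

\section{The case of one scale}

We let $v$ run over the places of $\Qb$, the archimedean ones being counted as embeddings in $\C$. We put $\epsilon_v=1$ at these, and $\epsilon_v=0$ elsewhere. If $\phi(v)$ depends only on the restriction of $v$ to a number field $F$, then $\int\phi\,dv$ is the sum of its values, with weight $[F_v:\Q_v]/[F:\Q]$ at a finite place and $1/[F:\Q]$ at an embedding. Thus $\int\log|\alpha|_v\,dv=0$ and $\int|\log|\alpha|_v|\,dv=2h(\alpha)$, where $h$ is the Weil height.

A sequence $x_j\in X(\Qb)$ is {\it generic} if each proper closed subset contains only finitely many of its terms. A {\it scale} for it is a sequence of integers $H_j\geq1$ such that $h(f(x_j))=O(H_j)$ for every $f\in K^*$. We pass to subsequences without notice, and often omit the index $j$.

The seminorms $b\mapsto H^{-1}\int|b(\rho_v(x))|\,dv$ on $M_\R$ are bounded, so we may assume that they converge. We call $b$ {\it small} if its limit seminorm is zero. By Dirichlet's theorem, no non zero element of $\Qb^*\otimes\R$ is small when $H=1$. The {\it span} of the sequence is the annihilator $V\subset N$ of the small elements. It is the least subspace such that $\int\dist(\rho_v(x),V)\,dv=o(H)$. When $M$ decreases, $V$ is replaced by its image.

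\subsection{The limit measure}

Assume that $H=1$, and that $X$ is smooth and affine, of dimension $d$. Since the heights are bounded, the uniform measures $\mu_j$ on the conjugates of $x_j$ form a tight sequence. We may assume that they converge to a probability measure $\mu$ on $X(\C)$. It gives the same mass to all the components.

\begin{lemma}\label{polar}
Complex submanifolds of dimension $<d$ have measure zero for $\mu$. If $\mathcal S\subset X(\C)$ is a real analytic subset, then $\mu$-almost every point of $\mathcal S$ lies on a full submanifold contained in $\mathcal S$.
\end{lemma}

\begin{proof}
We may assume $d\geq1$. Let $\phi$ be a holomorphic map from a neighbourhood of the closed unit polydisc of $\C^{d-1}$ to $X(\C)$, and let $Y$ be the image of the polydisc of radius $1/e$. For the first assertion, it suffices to show that $\mu(Y)=0$.

Fix $d$ algebraically independent regular functions on $X$, and a large number $A$. The constants $C$ below do not depend on $A$. There are at least $\exp(n^{d+1})$ polynomials $P$ in these functions, with partial degrees $<n$ and integer coefficients in $[0,e^n]$. The Taylor coefficients of $P\circ\phi$ are bounded by $e^{Cn}$, and $O_A(n^{d-1})$ of them have order $<An$. For large $n$, the box principle gives two polynomials for which the latter coefficients agree within $e^{-An}$. Their difference $P\neq0$ satisfies $|P|\leq e^{(C-A)n}$ on a neighbourhood $O$ of $Y$. For large $j$ we have $P(x_j)\neq0$, and the product formula gives $(A-C)\mu_j(O)\leq C$. So $\mu(Y)\leq C/(A-C)$, and we let $A$ tend to infinity.

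The set $\mathcal S$ is a countable union of connected real analytic submanifolds $\Sigma$. On each of them, $\dim_\C(T\Sigma+iT\Sigma)$ takes its maximal value $d'$ outside a proper analytic subset, which we treat by induction on the dimension. On the complement, $\Sigma$ is full if $d'=d$. If $d'<d$, the complexification of a local parametrization has constant rank $d'$, so $\Sigma$ lies locally in a complex submanifold of dimension $d'$.
\end{proof}

In particular, $\mu$ is not affected by shrinking $X$.

\subsection{Small characters}

We use two results of Yuan and Zhang (\cite{YZ}, \S5.3 and Theorem 5.4.3). Let $\bar L$ be a nef adelic line bundle on a quasi-projective variety $W/k$ of dimension $d$, with geometric degree $\deg L>0$, and let $h$ be a Weil height on $W$.

\smallskip
(YZ1) There are $c,c'>0$ such that $h_{\bar L}\geq ch-c'$ on a dense open subset of $W$.

(YZ2) If $h_{\bar L}$ tends to $0$ along a generic sequence, then on each component of $W(\C)$ the Galois orbits are equidistributed for the measure $c_1(\bar L)^d/\deg L$.

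\smallskip
\noindent In (YZ2), the height of $W$ is zero by the fundamental inequality, so the sequence is small in the sense of \cite{YZ}.

\begin{proposition}
Let $V$ be the span of a generic sequence with scale $H$.

{\rm (i)} If $H\to\infty$ and a Steinberg form $\omega$ vanishes on $V$, then $\ker\omega$ contains the rational hull of $V$.

{\rm (ii)} If $H=1$, then $\cT_y+V_\C=N_\C$ generically, on each component of $X(\C)$.
\end{proposition}

\begin{proof}
We first reduce to the case where $\cT_y\cap V_\C=0$ generically. In (i), we may assume that $\omega$ is reduced. Lemma \ref{trans}(ii) then gives this condition, and we must show that $V=0$. In (ii), if the condition fails, we pass to $N/U'$ by Lemma \ref{trans}(i) and use induction on $\dim N$. We now take $X=W$. Both assertions are clear if $d=\dim W$ is zero, so let $d\geq1$.

Choose small elements $a_1,\dots,a_d\in M_\R$ which are generically independent on $\cT_y$. For rational $a$, the functions $\max(0,a(\rho_v))$ are the Green functions of a nef adelic $\Q$-divisor, pulled back from $\mathbb P^1$ by a character. They depend on $a$ in a Lipschitz way relative to $|\rho_v|$, hence continuously for the boundary topology of \cite{YZ}. So $\sum_l\max(0,a_l(\rho_v))$ defines a nef adelic line bundle $\bar L$ on $W$, and $h_{\bar L}(x_j)=o(H_j)$.

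Where the functions $z_l=a_l(\rho+i\theta)$ are local coordinates, the Monge--Amp\`ere measure of $\sum_l\max(c_l,{\rm Re}\,z_l)$ is a fixed positive multiple of Lebesgue measure on $\{{\rm Re}\,z_l=c_l\}$. It is non zero for suitable constants $c_l$. For rational $a_l$, the degree is the total mass of this measure, whatever the $c_l$. By continuity of the Monge--Amp\`ere operator under locally uniform limits, $\deg L>0$.

In case (i), (YZ1) now gives $h(x_j)=o(H_j)$, so $V=0$.

In case (ii), we must show that the small elements form a space of dimension $d$. Otherwise, there are linearly independent small elements $a_0,\dots,a_d$, any $d$ of which are generically independent on $\cT_y$. Put $\eta_l=\bigwedge_{l'\neq l}dz_{l'}$, and work on the open set where no $\eta_l$ vanishes. By (YZ2), for each $l$ the measure $\mu$ is a positive constant times $|\eta_l|$ on the manifold $\{{\rm Re}\,z_{l'}=0,\ l'\neq l\}$. These $d+1$ manifolds therefore coincide with a single full submanifold $\Sigma$, which is not empty by Lemma \ref{polar}. On $\Sigma$, all the $dz_l$ are purely imaginary, so the holomorphic functions $\eta_l/\eta_0$ are real there. They also have constant modulus there. Hence they are real constants. By Cramer's rule, a non trivial real combination of the $a_l$ vanishes on all the $\cT_y$. This is a non zero small element of $\Qb^*\otimes\R$, which is impossible.
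\end{proof}

\section{The case of several scales}

\subsection{An interpolation determinant}

The next statement does not involve $X$. It says that numbers which satisfy an approximate multiplicative relation cannot be simultaneously close to 1, each at its own scale.

\begin{proposition}
Let $\alpha=(\alpha_1,\dots,\alpha_r)\in(\Qb^*)^r$ and positive integers $H_1,\dots,H_r$ depend on $j$, with $h(\alpha_l)=O(H_l)$. Assume that

{\rm (a)} for each non zero $u\in\Z^r$, we have $\alpha^u\neq1$ for large $j$;

{\rm (b)} for some fixed non zero $a\in\R^r$, the integral $\varepsilon_j=\int\big|\sum_l a_lH_l^{-1}\log|\alpha_l|_v\big|\,dv$ tends to $0$.

\noindent Put $g_v=\min_l H_l^{-1}(\lambda_v(\alpha_l)-B\epsilon_v)^+$. Then $\displaystyle\lim_{B\to\infty}\limsup_{j\to\infty}\int g_v\,dv=0$.
\end{proposition}

\begin{proof}
We may assume $\max|a_l|=1$. We choose in turn a large integer $\kappa$, then $B$ and $j$ large in terms of $\kappa$, and then a large common multiple $T$ of the $H_l$. The constants $C$ depend only on $r$ and on the bound for $h(\alpha_l)/H_l$. Put $T_l=T/H_l$, $Q=\kappa^{3r}$ and
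$$\cP=\big\{\big(T_l(ta_l+y_l)\big)_{l}\in\R^r:\ |t|\leq Q,\ |y_l|\leq1/\kappa\big\}.$$
This symmetric convex body has volume at least $2\kappa^{2r}\prod T_l$.

\medskip\noindent{\bf 4.1.1. Choice of a subspace.} For a subspace $L\subset\C^r$, let $w(L)$ be the maximum of $\prod_{l\in J}T_l$ over the sets $J$ such that $(u_l)_{l\in J}$ is a system of coordinates on $L$. Then $w(0)=1$, and $w$ is non decreasing in $L$. Call a subspace $L$ of dimension $\delta$ {\it rich} if
$$\#\big(2^{r-\delta}\cP\cap L\cap\Z^r\big)>\kappa^{2\delta}w(L).$$
For large $T$, the space $\C^r$ is rich, while $0$ is not. Let $L$ be rich of least dimension $\delta$, and put $\Gamma=2^{r-\delta}\cP\cap L\cap\Z^r$. By minimality, $\Gamma$ spans $L$. Moreover, two points of $\Gamma$ which are congruent modulo a subspace $L'\subsetneq L$ differ by a lattice point of $2^{r-\delta+1}\cP\cap L'$. Since $L'$ is not rich,
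\begin{equation}\label{cosets}
\#(\Gamma\bmod L')>\kappa^2\,w(L)/w(L').
\end{equation}

By Blichfeldt's inequality \cite{Bl}, a convex body in $\R^\delta$ whose points in a lattice lie in no affine hyperplane contains at most $\delta!\,{\rm vol}/{\rm covol}+\delta$ of them. Apply this to the projection of $L\cap\Z^r$ on a system of coordinates $J$. The covolume is the absolute value of the Pl\"ucker coordinate $p_J$ of $L\cap\Z^r$, and $\Gamma$ projects into a box of volume $\leq CQ^rw(L)$. Hence $|p_J|\leq CQ^r$. So $L$ belongs to a finite set depending only on $\kappa$. By (a), if $j$ and then $T$ are large, $\alpha^u$ takes more than $\kappa^2$ values on $\Gamma$.

Fix a set $J$ at which $w(L)$ is attained. By the exchange property, each $u_l$ is, on $L$, a combination of coordinates $u_{l'}$ with $l'\in J$ and $H_{l'}\leq H_l$. In particular, for $L'\subset L$, the maximum $w(L')$ is attained at a subset of $J$.

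\medskip\noindent{\bf 4.1.2. The zero estimate.} Let $\Gamma'$ be the set of sums of $\delta+1$ elements of $\Gamma$. Suppose that a non zero polynomial on the group $L\times\G_m$, of degree $\leq T_l$ in $u_l$ ($l\in J$) and $\leq\kappa$ in the last variable, vanishes at $(u,\alpha^u)$ for all $u\in\Gamma'$. Philippon's zero estimate (\cite{Ph}, Th\'eor\`eme 2.1) provides a proper connected algebraic subgroup $G'$ such that
$$\#\big(\{(u,\alpha^u):u\in\Gamma\}\bmod G'\big)\cdot\mathcal H(G')\leq C\,\mathcal H(L\times\G_m),$$
where $\mathcal H$ is the degree in $(\mathbb P^1)^{\delta+1}$ for the above multidegree. Here $G'$ is $L'\times\{1\}$ or $L'\times\G_m$ for some $L'\subset L$. So $\mathcal H(G')\geq w(L')$, while $\mathcal H(L\times\G_m)\leq C\kappa w(L)$. The number of classes exceeds $\kappa^2w(L)/w(L')$: by (\ref{cosets}) if $L'\neq L$, and by the count of the values of $\alpha^u$ if $L'=L$. For large $\kappa$, this is a contradiction.

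Consider the matrix of Laurent monomials
$$\Big(\prod_{l\in J}\binom{u_l}{t_l}\,Y^{qu}\Big),\qquad 0\leq t_l\leq T_l,\quad0\leq q\leq\kappa,\quad u\in\Gamma',$$
in the variables $Y=(Y_1,\dots,Y_r)$. Its rows are indexed by $(t,q)$, and their number is $n=(\kappa+1)\prod_J(T_l+1)$. We have just shown that it has rank $n$ at $Y=\alpha$. Let $\Delta\in\Z[Y^{\pm1}]$ be a minor of order $n$ with $\Delta(\alpha)\neq0$.

\medskip\noindent{\bf 4.1.3. Size and order of vanishing.} The exponents of $\Delta$ lie in $Cn\kappa\cP$. Since $|u_l|\leq CQT_l$ on $\Gamma'$, each binomial coefficient is at most $(CQ)^{T_l}$ in absolute value. For large $T$, the sum of the absolute values of the coefficients of $\Delta$ is therefore at most $\exp(CnT\log\kappa)$.

Give weight $H_l$ to both $Y_l-1$ and $u_l$, and expand each row by
$$Y^{qu}=\sum_\nu\prod_l\binom{qu_l}{\nu_l}(Y_l-1)^{\nu_l}.$$
In any row, the coefficient of a monomial of weight $\beta$ in $Y-1$ is a polynomial in $u$ of weight at most $\beta+rT$. Put $\kappa_1=(\kappa/2)^{1/r}$. By the choice of $J$, the polynomials of weight $\leq\kappa_1T$ restrict on $L$ to a space of dimension at most $\prod_J(\kappa_1T_l+1)\leq n/2$. In a non zero term of the multilinear expansion of $\Delta$, the $n$ polynomials in $u$ are linearly independent on $L$, so at least $n/2$ of them have weight $>\kappa_1T$. Hence all the monomials of $\Delta\in\Z[[Y-1]]$ have weight at least
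$$R=\tfrac12(\kappa_1-r)\,nT .$$

\medskip\noindent{\bf 4.1.4. The product formula.} We claim that at every place,
$$\log|\Delta(\alpha)|_v\leq-Rg_v+CnT\Big(\epsilon_v\log\kappa+\sum_l\frac{|\log|\alpha_l|_v|}{H_l}+\kappa Q\Big|\sum_l\frac{a_l\log|\alpha_l|_v}{H_l}\Big|\Big).$$
If $g_v=0$, this follows from the bounds on the exponents and on the coefficients. If $g_v>0$, then $|\alpha_l-1|_v\leq\exp(-B\epsilon_v-H_lg_v)$ for all $l$. At a finite place, the expansion in $\Z[[Y-1]]$ gives the claim. At an archimedean place, substitute $Y_l=1+(\alpha_l-1)z^{H_l}$. The resulting function of $z$ vanishes at $0$ to order at least $R$. On the disc $|z|\leq e^{g_v}$ we have $|Y_l-1|\leq e^{-B}$, so the function is bounded there by $\exp(CnT\log\kappa)$ once $B$ is large in terms of $\kappa$. The claim follows from the Schwarz lemma at $z=1$.

Integrating over $v$, we get $(\kappa_1-r)\int g_v\,dv\leq C(\log\kappa+\kappa Q\varepsilon_j)$. So the double limit is at most $C\log\kappa/(\kappa_1-r)$, and we let $\kappa$ tend to infinity.
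\end{proof}

\subsection{Relations of weight two}

\begin{proposition}
For $0\leq i\leq p$, let $x_i=(x_{i,j})_j$ be a generic sequence on a variety $X_i$, with scale $H_i$ and span $V_i\subset N_i$, and let $\omega_i$ be a Steinberg form on $N_i$. Assume that $H_0=1$ and $H_i/H_{i-1}\to\infty$, and let $\mu$ be the limit measure of $x_0$. Suppose that

\smallskip
{\rm (a)} $\displaystyle\iint\Big|\sum_iH_i^{-2}\,\omega_i\big(\rho_v(x_i),\rho_{v'}(x_i)\big)\Big|\,dv\,dv'$ tends to $0$;

{\rm (b)} $D_{\omega_0}$ takes finitely many values on a set of full measure for $\mu$.

\smallskip\noindent Then $\omega_0=0$, and $V_i\subset\ker\omega_i$ for $i\geq1$.
\end{proposition}

\begin{proof}
Fix a Steinberg expression of each $\omega_i$, and enlarge $M_i$ so that it contains the functions $f$ and $1-f$ which occur. Choose a norm on $\mathbf M=\bigoplus M_{i,\R}$, and put
$$\omega=\bigoplus\omega_i,\qquad r_v=\big(\rho_v(x_i)/H_i\big)_i,\qquad b_v=\omega(r_v,\cdot)\in\mathbf M .$$
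We may assume that the seminorms $b\mapsto\int|b(r_v)|\,dv$ converge on $\mathbf M$. Let $A$ be the kernel of their limit. Since $\int|r_v|\,dv$ is bounded, the definition of $A$ and (a) give
\begin{equation}\label{dist}
\int\dist(r_v,A^\perp)\,dv\to0,\qquad\int\dist(b_v,A)\,dv\to0 .
\end{equation}
The second relation shows that $\omega(\cdot,y)\in A$ for $y\in A^\perp$. Thus $A^\perp$ is isotropic.

\medskip\noindent{\bf 4.2.1. The tame symbols are small.} Let $B\geq1$. By (\ref{tame}), there are fixed real numbers $c_l$ and fixed functions $\chi_l$, each on some $X_{i(l)}$, such that
$$b_v=\sum_lc_l\tau_{l,v}[\chi_l]+e_v,\qquad\tau_{l,v}=H_{i(l)}^{-1}\big(\lambda_v(\chi_l(x_{i(l)}))-B\epsilon_v\big)^+ ,$$
where the $i$-th component of $e_v$ is $O(B\epsilon_v/H_i)$. Call a set $I$ of indices {\it bad} if the span of the $[\chi_l]$, $l\in I$, contains a non zero element of $A$. We claim that for bad $I$,
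\begin{equation}\label{bad}
\lim_{B\to\infty}\limsup_j\int\min_{l\in I}\tau_{l,v}\,dv=0 .
\end{equation}
Decreasing $I$, we may assume that the $[\chi_l]$ are linearly independent. Their values satisfy hypothesis (b) of Proposition 2, which gives (\ref{bad}) unless a fixed multiplicative relation between these values holds along a subsequence. In that case, let $i$ be the largest index involved in the relation, and let $\psi$ be the part of it which comes from $X_i$. The function $\psi$ is not a root of unity, so $\psi(x_i)\neq1$ for large $j$. A smaller index is therefore involved too, so $H_i\to\infty$ and $h(\psi(x_i))=o(H_i)$. Since $H_i\min_I\tau_{l,v}\leq\lambda_v^+(\psi(x_i))+O(\epsilon_v)$, we again obtain (\ref{bad}).

Let $t_v$ be the maximum of $\min_{l\in I}\tau_{l,v}$ over the bad sets $I$, with $t_v=0$ if there are none. The set $\{l:\tau_{l,v}>t_v\}$ is not bad. So the norm of $\sum c_l(\tau_{l,v}-t_v)^+[\chi_l]$ is at most a constant times its distance to $A$. It follows that
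\begin{equation}\label{key}
|b_v|\leq C\big(\dist(b_v,A)+t_v+|e_v|\big),
\end{equation}
with $C$ independent of $j$, $v$ and $B$. By (\ref{dist}) and (\ref{bad}), the integrals of the first two terms on the right tend to $0$ when $j$, and then $B$, tend to infinity.

\medskip\noindent{\bf 4.2.2. The form $\omega_0$ is constant.} Let $y\in\supp\mu$, and let $O$ be a compact neighbourhood of $y$. A positive proportion of the conjugates of $x_0$ lie in $O$. By Markov's inequality, we can choose among them embeddings $v=v_j$ such that $r_v$ is bounded and $\dist(r_v,A^\perp)\to0$. In the limit, we obtain a vector $(\rho(y'),y_1,\dots,y_p)\in A^\perp$ with $y'\in O$.

Let $i\geq1$, and let $f$ occur in $\omega_i$. Since $H_i\to\infty$, the pair $(y_i[f],y_i[1-f])$ lies on one of the two axes of $\R^2$, or on the diagonal. Each choice of one of these lines for every $f$ defines a subspace $N''\subset\bigoplus_{i\geq1}N_i$ on which $\bigoplus_{i\geq1}\omega_i$ vanishes. The projection of $A^\perp\cap(N_0\oplus N'')$ to $N_0$ is then isotropic for $\omega_0$. Letting $O$ shrink, we see that $\rho(\supp\mu)$ lies in a finite union of isotropic subspaces.

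Now project to the variety $W$ on which $\omega_0$ is reduced. In view of (b), Lemmas \ref{polar} and \ref{real} show that $\omega_0(\rho(y),t)=0$ for $\mu$-almost all $y$ and all $t\in N_0^{geo}$. For fixed $B$, the archimedean integral of $\min(|b_v(t)|,B)$ therefore tends to $0$. As $|e_v|=O(B\epsilon_v)$, we deduce from (\ref{key}) that $\int|b_v(t)|\,dv\to0$. In other words, $\omega_0(V_0,N_0^{geo})=0$.

The space $\cT_y$ is thus orthogonal to $V_0$ and to itself. By Proposition 1(ii), it lies generically in the kernel of $\omega_0$. Hence $N_0^{geo}\subset\ker\omega_0$, that is, $\omega_0\in\Lambda^2(\Qb^*\otimes\R)$.

\medskip\noindent{\bf 4.2.3. Elimination of the constant.} The term $i=0$ in (a) is now independent of $j$. If $p\geq1$, choose $j'=j'(j)$ increasing so fast that $H_{1,j'}/H_{p,j}\to\infty$. Consider the $2p$ sequences $x_{i,j}$ and $x_{i,j'}$ ($i\geq1$), with the forms $\omega_i$ and $-\omega_i$ respectively. By subtraction, they satisfy (a), with no term of bounded scale. Step 4.2.1 did not use (b), so it applies to them, and this time $\int|e_v|\,dv\to0$ for fixed $B$. By (\ref{key}), we get
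$$\int|\omega_i(\rho_v(x_i)/H_i,\cdot)|\,dv\to0\qquad(i\geq1),$$
which means that $V_i\subset\ker\omega_i$.

Whether $p\geq1$ or not, (a) now reduces to $\omega_0(\rho_v,\rho_{v'})=0$ for all $v,v'$. By Dirichlet's theorem, $\omega_0=0$.
\end{proof}

\section{End of proof of Theorem 2}

We return to a family of motives, with the notation of \S1.2. For a complex linear form $\xi$ on $\fu_2$, put $\omega_\xi(y,y')=\xi([y,y'])$ for $y,y'\in N$. By (F3), the real and imaginary parts of $\omega_\xi$ are Steinberg forms. We have $s_1=2\rho$, and (\ref{ode}) gives $ds_2=2i[d\theta,\rho]$. So, by (\ref{bw}),
\begin{equation}\label{s2}
\xi(s_2)=-2i\,(D_{{\rm Re}\,\omega_\xi}+iD_{{\rm Im}\,\omega_\xi})+\text{a locally constant function}.
\end{equation}
In particular, $s_2$ is bounded on $X(\C)$.

\subsection{The ideal attached to a subfield}

\begin{lemma}\label{normal}
Let $K'$ and $N'$ be as in Lemma \ref{temp}. The complex Lie algebra $\fn$ generated by $N'$ is an ideal of $\fu$. After shrinking $X$, the function $s\bmod\fn$ comes from a function on $X'(\C)$, where $X'$ is a smooth model of $K'$, closed in an affine space. Its component of degree $m$ is $O((1+\log^+\|y\|)^m)$ for $y\in X'(\C)$.
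\end{lemma}

\begin{proof}
By Lemma \ref{temp}, a linear form which kills $[N',N']$ kills $[N,N']$. So $N$ normalizes $\fn$.

We may assume that $X\to X'$ is smooth and surjective, with connected fibres. Along the fibre through a point $y_0$, the forms $\Omega$ and $\bar\Omega$ take their values in $N'_\C$. By (\ref{ode}), we have $S=\Phi S(y_0)\Psi$ on this fibre, where $\Phi$ and $\Psi$ are the solutions of $d\Phi=\Omega\Phi$ and $d\Psi=\Psi\bar\Omega$ which equal 1 at $y_0$. They take their values in $\exp\fn$. Since $S$ is single-valued, their values after a loop $\gamma$ satisfy
$$S(y_0)^{-1}\Phi_\gamma S(y_0)=\Psi_\gamma^{-1}.$$
If $y_0$ is very general, the periods $\int_\gamma\Omega$ span $N'_\C$: they are rational multiples of $2\pi i$, and a character with a single-valued logarithm on the fibre is constant on it, hence lies in $K'$. So the $\log\Phi_\gamma$ generate $\fn$, and $S(y_0)$ normalizes $\fn$. Therefore the $s_m(y_0)$ normalize $\fn$, and by continuity this holds for every $y_0$. By Lemma \ref{gen}, $\fn$ is an ideal.

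Modulo $\exp\fn$, the function $S$ is constant on the fibres. It descends to $X'$, where it satisfies the image of (\ref{ode}). There, $ds_m$ is linear in $\Omega,\bar\Omega$, with coefficients which are polynomials of weight $m-1$ in $s_1,\dots,s_{m-1}$. On a normal crossings compactification of $X'$, the form $\Omega\bmod N'$ has logarithmic poles. So each point $y$ is joined to a fixed compact set by a radial path along which $\int|\Omega|=O(1+\log^+\|y\|)$. The bound follows by induction on $m$.
\end{proof}

\subsection{Passing to the limit}

Suppose that Theorem 2 is false. Since $\Qb$ is countable, there is a generic sequence $x=(x_j)$ such that no $\fu_{x_j}$ contains $\fu_{\geq2}$.

By a diagonal extraction, we may assume that $(1+h(f(x)))/(1+h(g(x)))$ has a limit in $[0,\infty]$ for all $f,g\in K$. For given $f$, the functions $g$ with $h(g(x))=O(1+h(f(x)))$ form a subfield which is algebraically closed in $K$. These subfields are totally ordered, so they form a finite chain $K_0\subset\dots\subset K_p=K$. Let $x_i$ be the image of our sequence in a model $X_i$ of $K_i$. We can choose scales $H_i$ for the $x_i$, with $H_0=1$ and $H_i/H_{i-1}\to\infty$, such that $h(f(x))\gg H_i$ for $f\in K_i\setminus K_{i-1}$, $i\geq1$. Put $M_i=M\cap(K_i^*\otimes\Q)$. Let $V_i\subset N_i$ be the span of $x_i$, and let $\mu$ be the limit measure of $x_0$.

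Let $\fn^{i+1}$ be the ideal attached to $K_i$ by Lemma \ref{normal}, and let $\fn^0=\fu$. Put
$$\fg^i=\fn^i/\fn^{i+1},\qquad\fg=\fg^0\times\dots\times\fg^p .$$
Then $\fg^0_1=N_{0,\C}$. For $i\geq1$, the algebra $\fg^i$ is generated by $\fg_1^i$, which is the annihilator of $M_{i-1}$ in $N_{i,\C}$. The small elements of $M_i$ are exactly those of $M_{i-1}$, so $\fg_1^i$ is the rational hull of $V_i$. We write $s^0=s\bmod\fn^1$, a function on $X_0(\C)$.

Identify $\fu$ with $\fg$ as a graded vector space, by means of graded splittings of the filtration. Let $\phi_j$ be the linear map which multiplies $\fg^i_m$ by $H_i^{-m}$. For $i\leq i'$, the bracket in $\fu$ of $\fg^i_m$ and $\fg^{i'}_{m'}$ has components only in the $\fg^{i''}_{m+m'}$ with $i''\geq i'$. Transport by $\phi_j$ multiplies such a component by $H_i^mH_{i'}^{m'}/H_{i''}^{m+m'}$, which tends to $0$ unless $i=i'=i''$. So the transported brackets converge to the bracket of the product $\fg$.

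We may assume that the graded spaces $\phi_j(\fu_{x_j})$ converge in a Grassmannian. Their limit $\fh$ is a graded subalgebra of $\fg$. For reasons of dimension, $\fh$ does not contain $\fg_{\geq2}$. We shall contradict this, using two observations.

\medskip
(A) {\it We have $\int\dist(\phi_j\rho_v(x),\fh_1)\,dv\to0$, and the projection of $\fh_1$ to $\fg^i_1$ contains $V_i$.}

\smallskip
Indeed, the coordinates on the factor $\fg_1^i$ belong to $M_{i,\C}$, so $\int|\phi_j\rho_v(x)|\,dv$ is bounded. As $\rho_v(x)\in\fu_x$, the first assertion follows. The $i$-th component of $\phi_j\rho_v(x)$ differs from $\rho_v(x_i)/H_i$ by terms of lower scale, whose norms have integrals tending to $0$. This gives the second assertion.

\medskip
(B) {\it For $y\in\supp\mu$, there is an element of $\fh$ whose component in $\fg^0$ is $s^0(y)$, and whose components in $\fg_2^1,\dots,\fg_2^p$ are zero.}

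\smallskip
Indeed, let $O$ be a compact neighbourhood of $y$. By Markov's inequality, there are embeddings $\sigma=\sigma_j$ with $x_0^\sigma\in O$ and $\log^+\|x_i^\sigma\|=O(H_i)$ for all $i$. By Lemma \ref{normal}, the vectors $\phi_js(x^\sigma)\in\phi_j(\fu_x)$ are bounded. Since $s_2$ is bounded, their components in $\fg_2^i$ tend to $0$ for $i\geq1$. So the assertion holds at some point of $O$. It is a closed condition, and we let $O$ shrink to $y$.

\subsection{Conclusion}

\noindent{\bf 5.3.1. Degree two.} Let $\xi=\sum\xi^i$ be a linear form on $\fg_2=\bigoplus\fg^i_2$ which kills $\fh_2$. View $\xi^i$ as a form on $\fu_2$. It kills $\fn_2^{i+1}$, so $\omega_{\xi^i}$ is a form on $N_i$. Its real and imaginary parts are Steinberg forms over $K_i$, by \S2.1.

The form $\xi$ kills $[\fh_1,\fh_1]$. By (A), the real parts of the $\omega_{\xi^i}$ satisfy hypothesis (a) of Proposition 3, and so do their imaginary parts. By (B), the function $\xi^0(s^0_2)$ vanishes on $\supp\mu$, so (\ref{s2}) gives hypothesis (b). Propositions 3 and 1(i) show that every $\omega_{\xi^i}$ vanishes on $\fg_1^i$. Therefore
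\begin{equation}\label{two}
[\fg_1,\fg_1]\subset\fh .
\end{equation}

\medskip\noindent{\bf 5.3.2. The unbounded scales.} Let $i\geq1$. By Proposition 1(i), a linear form on $\fg_2^i$ which kills $[V_i,V_i]$ is zero. So the subalgebra of $\fg^i$ generated by $V_i$ contains $\fg_2^i$. It is then normalized by $\fg_1^i$, hence is an ideal, and contains $\fg^i_{\geq2}$. Consequently $\fg^i_{m+1}=[V_i,\fg^i_m]$ for $m\geq2$.

Now $\fg_2^i\subset\fh$ by (\ref{two}), and each element of $V_i$ lifts to $\fh_1$ by (A). Since $\fg$ is a product, induction on $m$ gives $\fg^i_{\geq2}\subset\fh$.

\medskip\noindent{\bf 5.3.3. The bounded scale.} Let $\fk\subset\fg^0$ be the graded subalgebra generated by $V_0$ and by the $s^0_m(y)$, $y\in\supp\mu$. By (A) and (B), it lies in the projection of $\fh$. In view of 5.3.2, it remains to prove that $\fk\supset\fg^0_{\geq2}$.

Proposition 3 with $p=0$ applies to the real and imaginary parts of $\omega_\xi$, for any $\xi$ on $\fg_2^0$ which kills $\fk_2$. Hence $[N_0,N_0]\subset\fk$.

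Write now $S=\exp s^0$. By Lemma \ref{polar} and Proposition 1(ii), $\mu$-almost every $y$ satisfies $\cT_y+V_{0,\C}=N_{0,\C}$ and lies on a full submanifold $\Sigma$ on which $S\in\exp\fk$. For $t\in T_y\Sigma$, equation (\ref{ode}) gives
$$\Ad(S^{-1})\,\Omega(t)+\overline{\Omega(t)}=S^{-1}dS(t)\in\fk .$$
Removing the component of degree 1, we find $(\Ad(S^{-1})-1)\,\Omega(t)\in\fk$. These vectors $\Omega(t)$ span $\cT_y$ over $\C$, and $V_0\subset\fk$. So the unipotent operator $\Ad S(y)$ on $\fg^0/\fk$ fixes the image of $N_0$. Its logarithm kills this image, so $[s^0_m(y),N_0]\subset\fk$ for all $m$. By continuity, this holds on all of $\supp\mu$.

The elements $z\in\fk$ with $[z,N_0]\subset\fk$ form a subalgebra, and we have shown that it contains the generators of $\fk$. Thus $\fk'=\fk+N_{0,\C}$ is a subalgebra of $\fg^0$. Each component of $X_0(\C)$ meets $\supp\mu$, so it contains a point where $S\in\exp\fk'$. By (\ref{ode}), $S\in\exp\fk'$ everywhere. Lemma \ref{gen} now gives $\fk'=\fg^0$, whence $\fk\supset\fg^0_{\geq2}$.

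We have proved that $\fh\supset\fg_{\geq2}$. This is the required contradiction, and Theorem 2 follows. \qed

\subsection{Further comments}

\noindent{\bf Remark 1} (on products). Theorem 1 fails in the Hopf algebra of mixed Tate motives. There, the iterated integral attached to $(1,0,0,x)$ is $\frac12(\log x)^2$, and $(\log x^n)^2=n^2(\log x)^2$. It is thus necessary to work modulo products.

\medskip
\noindent{\bf Remark 2} (on the hypotheses). Motives enter the proof of Theorem 2 only through Lemma \ref{gen}. The rest of the argument uses (F3) and a single-valued unipotent solution of (\ref{ode}) with $s_1=2\rho$.

\medskip
\noindent{\bf Remark 3} (on effectivity). The proof proceeds by contradiction and extraction of subsequences. It gives no value for $c(m,r)$, and does not determine $X^\circ$.

\section{Appendix: Zilber--Pink over a curve}

Let $W$ be the closure of the image of $X$ in the torus attached to a basis of $M$. Since this basis is multiplicatively independent, $W$ lies in no proper algebraic subgroup. By Lemma \ref{gen} and Dirichlet's theorem, $\fu_{x,1}$ is the Lie algebra of the smallest algebraic subgroup which contains the image of $x$. Theorem 2 therefore has the following consequence, in any dimension.

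\begin{proposition}
For $x\in X^\circ(\Qb)$, the codimension of $\fu_x$ in $\fu$ equals the codimension of the smallest algebraic subgroup of the torus which contains the image of $x$.
\end{proposition}

We can now prove Theorem 3. Let $X$ be a curve, so that $X\setminus X^\circ$ is finite. If $W$ is a point, Proposition 4 gives $\fu_x=\fu$ on $X^\circ$. Otherwise, $W$ is a curve and $X\to W$ has finite fibres. Maurin's theorem \cite{Mau} states that an irreducible curve over $\Qb$ in a torus, which lies in no proper algebraic subgroup, has only finitely many points in the union of the algebraic subgroups of codimension $\geq2$. Together with Proposition 4, this proves Theorem 3. \qed

\noindent{\it AMS Classification}: 11G55, 11G50, 11J86, 14C15, 19F27.

\medskip
\noindent{\it Key words}: polylogarithms, mixed Tate motives, Bloch group, heights, specialization, Zilber--Pink conjecture.

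\end{document}
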